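# Recognizing totally balanced matrices, strongly chordal graphs and chordal bipartite graphs in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic linear-time algorithm that decides whether a sparse 0/1 matrix is totally balanced and, if so, finds a Γ-free ordering. It follows that strongly chordal graphs, chordal bipartite graphs and β-acyclic hypergraphs can be recognized in linear time. The best previous bound for sparse inputs of size N was O(N log N), due to Paige and Tarjan (1987). As in Köhler and Mouatadid's linear-time LexDFS, we first cut the input into layers using integer counters, then refine each layer in place.

## 1. Introduction

A 0/1 matrix is *totally balanced* if its bipartite row–column incidence graph has no induced cycle of length at least 6. Equivalently, its rows and columns can be ordered so that

$$\Gamma=\begin{pmatrix}1&1\\1&0\end{pmatrix}$$

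does not occur as a submatrix [2, 10, 12]. The matrix is given by the list of its ones. Its *size* N is the number of rows plus columns plus ones.

**Previous results.** The fastest known recognition algorithms compute a doubly lexical ordering and test it for Γ.

| Authors | Time |
|---|---|
| Lubiw [12] | O(N log² N) |
| Paige and Tarjan [13] | O(N log N) |
| Spinrad [15] | O(rows × columns) |

For strongly chordal and chordal bipartite graphs with n vertices and m edges, this gives O(min{(n+m) log n, n²}). Uehara [17] announced a linear-time algorithm in 2002. To my knowledge it was later found to be flawed, and subsequent work treats the problem as open. Berry, Brandstädt and Engel [3] call linear-time recognition of chordal bipartite graphs "a long-standing open question".

**New results.** We work on the standard word RAM with Θ(log N)-bit words.

**Theorem 1.** There is a deterministic O(N)-time algorithm that decides whether a 0/1 matrix of size N is totally balanced and, if it is, outputs a Γ-free ordering.

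**Corollary 2.** The following tasks can be done in deterministic linear time:

1. recognizing chordal bipartite graphs;
2. recognizing β-acyclic hypergraphs and finding a nest-point elimination ordering;
3. recognizing strongly chordal graphs and finding a strong elimination ordering.

The result is asymptotic, and the constants are very large. We do not compute a doubly lexical ordering.

**Method.** Köhler and Mouatadid [11] compute a LexDFS ordering of a cocomparability graph without maintaining a lexicographic order on all unvisited vertices. They find a sequence of layers by counting, and then refine each layer in place using information from earlier layers.

Our algorithm has a similar outline. Their layers are antichains of a poset, while ours are differences of nested convex sets. Earlier layers influence a layer only through one counter per row, so all layers can be refined independently. The main step (Section 5) cuts a layer into layers of polylogarithmic size in linear time. After two such rounds, table lookup finishes the job.

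Borrowed ideas are credited where they are used. We freely use the fact that strings over {1,…,n} can be sorted in time O(n + total length) [1]. Logarithms are to base 2.

## 2. Convex sets and layers

Let V be the set of columns and B the incidence graph. We treat each row as a subset of V. Unless stated otherwise, the matrix is assumed to be totally balanced; Section 6 removes this assumption. The property is inherited by submatrices and by the transpose.

The *trace* of a row r on X ⊆ V is r∩X. A row *splits* a set F if it meets F but does not contain F.

A *bridge* for X is an induced path of B whose two ends are in X, which has at least one internal column, and whose internal columns all lie outside X. The set X is *convex* if it has no bridge. This is an induced-path convexity in the spirit of Farber and Jamison [8]. If X is convex, then every induced path with both ends in X has all its columns in X. The sets ∅ and V are convex.

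**Lemma 3.**

(a) Every row is convex.

(b) If X is convex and two rows share a column outside X, then their traces on X are comparable under inclusion.

*Proof.* (a) Every row on a bridge for r contains an internal column, so it is not r. Adding the vertex r to the bridge gives an induced cycle of length at least 6.

(b) Let y ∈ (r∩r′)∖X. If X contained x ∈ r∖r′ and x′ ∈ r′∖r, then x, r, y, r′, x′ would be a bridge. ∎

A *layer* is a pair (X,F) of disjoint sets such that X and X∪F are both convex.

**Lemma 4 (splitting).** Let (X,F) be a layer.

(a) Let r be a row such that no row r′ splitting F has r′∩X ⊋ r∩X. Then X∪(r∩F) is convex.

(b) If no row splits F, then X∪D is convex for every D ⊆ F.

*Proof.* (a) Suppose P is a bridge for X∪(r∩F). Since X∪F is convex, the internal columns of P lie in F∖r. Since X and r are convex, the ends of P are not both in X and not both in r. So one end is some x ∈ X∖r, and the other is some d ∈ r∩F.

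Let r′ be the row next to x on P. It contains an internal column of P but does not contain d, so it splits F. As x ∈ r′∖r, the hypothesis gives a column x′ ∈ X with x′ ∈ r∖r′.

The subgraph of B induced by the vertices of P together with r and x′ is connected. Take a shortest path from x to x′ in this subgraph. The only neighbour of x in the subgraph is r′, which does not contain x′. So the path has an internal column. All its internal columns lie in F. It is therefore a bridge for X, a contradiction.

(b) A bridge for X∪D would have an end d ∈ D and an internal column y ∈ F. Both rows next to y contain F, and hence contain d. But an end of an induced path has only one neighbour on the path. ∎

A *layering* is an ordered partition of V in which the union of every initial sequence of parts is convex. By Lemma 4, any part with at least two columns can be subdivided: use a splitting row of largest trace, or use (b) if there is none. Hence a layering into singletons v₁,…,vₙ exists.

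By Lemma 3(b), such an ordering is *nested*: for every i, the traces on {v₁,…,vᵢ} of the rows containing vᵢ form a chain.

The next two lemmas are standard (compare [2, 12]). We include their proofs.

**Lemma 5.** A totally balanced matrix with c columns has at most cj distinct nonempty rows of size at most j. In particular it has at most c² distinct nonempty rows.

*Proof.* In a nested ordering, the rows with a given last column form a chain. Distinct members of a chain have distinct sizes. ∎

**Lemma 6.** There is an O(N)-time test that takes an arbitrary 0/1 matrix and a column ordering and has the following properties. If the ordering is nested, the test accepts. If the test accepts, the matrix is totally balanced and the test outputs a Γ-free ordering.

*Proof.* Sort the rows in decreasing lexicographic order as 0/1 vectors, with the first column most significant. This is string sorting on their lists of positions, each followed by a terminator larger than every position.

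A *violation* consists of rows r < r′ and columns v < v′ with v,v′ ∈ r′, v′ ∈ r and v ∉ r. Accept if there is no violation. Reversing both orders then gives a Γ-free ordering.

Suppose the column ordering is nested. In a violation, the trace of r on the columns up to v′ would be a proper subset of that of r′. This contradicts the sorting, so the test accepts.

An induced cycle of length at least 6 always gives a violation. Take its last column v′, the two rows r < r′ next to v′ on the cycle, and the other neighbour v of r′ on the cycle.

It remains to detect violations. Take one minimizing the sum of the row distance and the column distance. If a row r″ between r and r′ contained v′, then (r,r″) or (r″,r′) would give a closer violation. The same argument applies to columns. So r is the preceding one in column v′, and v is the preceding one in row r′. We therefore need one membership query for each one (r′,v′) of the matrix. Grouping the queries by row answers them all in O(N) time. ∎

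## 3. One counter per row

Let (X₀,C) be a layer. We define its *view* as follows. Among the rows having a given nonempty trace on C, keep one with |r∩X₀| largest. Let R be the set of kept rows. Let κ(r) ∈ {0,…,|R|−1} be the rank of |r∩X₀| among the distinct values taken on R.

The view consists of C, the traces r∩C for r ∈ R, and κ. Its size is

$$M=|C|+\sum_{r\in R}|r\cap C|.$$

By Lemma 5, |R| ≤ |C|² and M ≤ |C|+|C|³.

The views of all parts of a layering can be built together in O(N) time. List each row in layering order and cut it into one segment per part. A running count gives |r∩X₀| for each segment. One global string sort identifies equal segments, and one radix sort computes the ranks. The sizes of the views sum to at most N.

For X₀ ⊆ X ⊆ X₀∪C, the *key* of r ∈ R is

$$a(r)=\kappa(r)+|r\cap X\cap C|.$$

Keys are *monotone*: r∩X ⊆ r′∩X implies a(r) ≤ a(r′), and proper inclusion implies strict inequality.

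**Lemma 7.** Let X be convex, with X₀ ⊆ X ⊆ X₀∪C.

(a) If r,r′ ∈ R share a column outside X and a(r′) ≤ a(r), then r′∩X ⊆ r.

(b) Let (X,F) be a layer with F ⊆ C. If the key of r ∈ R is at least the key of every row of R that splits F, then X∪(r∩F) is convex. If no row of R splits F, then X∪D is convex for every D ⊆ F.

*Proof.* Part (a) follows from Lemma 3(b) and monotonicity.

For (b), let r′ be any row of the matrix that splits F. Let r″ ∈ R be the kept row with the same trace on C. Then r″ splits F too. Lemma 3(b), applied to X₀, gives r′∩X₀ ⊆ r″, and hence r′∩X ⊆ r″. So r′∩X ⊋ r∩X would imply a(r″) > a(r). Both statements now follow from Lemma 4. ∎

The next lemma is the maximum cardinality search of Tarjan and Yannakakis [16], started from the counters κ.

**Lemma 8.** Given a view and S ⊆ R, one can compute in O(M) time a sequence of *selected* rows of S with the following properties. Every column y ∈ C lying in a row of S lies in a selected row. Writing p(y) for the first such row, and comparing selected rows by their positions in the sequence,

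> (∗) if r ∈ S and z ∈ r∩C, then p(z) contains r∩X₀ and every y ∈ r∩C with p(y) ≤ p(z).

*Proof.* Work in the submatrix with rows S and columns X₀∪C. The set X₀ is convex in this submatrix. Start with Z = X₀. While some row of S meets C∖Z, select such a row with largest key relative to Z, and add its columns to Z. By monotonicity and Lemma 4(a), Z remains convex in the submatrix.

Just before p(z) is selected, r and p(z) share the column z ∉ Z. By Lemma 3(b) and the choice of a largest key, r∩Z ⊆ p(z). At this moment Z contains X₀ and all y with p(y) < p(z). Columns with p(y) = p(z) lie in p(z) by definition. This proves (∗).

Keep the rows in buckets by key. There are at most M key increments, and all keys are O(M). The pointer to the largest nonempty bucket therefore moves O(M) steps in total. Each extracted row is scanned once and then selected or discarded. ∎

## 4. Ordering the rows so that columns have few runs

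Given a row ordering, a *run* of a column is a maximal interval of rows containing that column.

**Lemma 9.** Consider a totally balanced matrix with distinct nonempty rows, c columns and e ones. Let k ≥ 1 be an integer. In O(c + e + k log(e+2)) time one can order the rows so that the total number of runs is

$$O\big(e/k+ck\log(e+2)\big).$$

*Proof.* Put d₀ = 1 and dᵢ₊₁ = dᵢ + ⌊dᵢ/k⌋ + 1. Group the rows according to the interval [dᵢ,dᵢ₊₁) containing their size. There are O(k log(e+2)) groups. Rows r,r′ of one group satisfy |r′|−|r| ≤ |r|/k.

Apply Lemma 8 to each group separately, with X₀ = ∅ and with C the union of the group. Put new(r) = {y ∈ r : p(y) = r}. Within a group these sets are disjoint.

We build a tree on all the rows, rooted at an artificial empty row.

- If new(r) = r, the parent π(r) is the root.
- Otherwise choose z ∈ r∖new(r) with p(z) latest, and put π(r) = p(z).

In the second case π(r) is selected, and it precedes r if r is also selected. So there are no cycles. By (∗), r∖π(r) ⊆ new(r). Writing ⊕ for symmetric difference, in both cases

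$$|r\oplus\pi(r)|=2|r\setminus\pi(r)|+|\pi(r)|-|r|\le 2|\mathrm{new}(r)|+|r|/k.$$

The sum W of these edge weights is thus O(e/k + ck log(e+2)).

Order the rows in preorder, as in the usual conversion of a low-crossing tree to a path [4]. Place the empty row at both ends. By the triangle inequality along an Euler tour, the symmetric differences of consecutive rows have total size at most 2W. This total is exactly twice the number of runs. ∎

## 5. Cutting a layer into polylogarithmic layers

Put Λ = ⌈log(N+1)⌉²⁰.

**Proposition 10.** After a single O(N)-time preprocessing, the following holds. Suppose we are given the view of a layer (X₀,C), of size M ≤ N, with κ ≤ Λ². Put

$$L=\lceil\log(M+1)\rceil,\qquad \Delta=L^{20}.$$

In O(M) time we can partition C into sets D₁,D₂,… of size at most Δ such that every set X₀∪D₁∪…∪Dᵢ is convex.

If |C| ≤ Δ there is nothing to do, so assume M > Δ. Call r ∈ R *small* if |r∩C| ≤ Δ, and *big* otherwise. There are at most M/Δ big rows. In this section, all rows belong to R.

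### 5.1 The procedure

The set X consists of X₀ and the columns *emitted* so far. The remaining columns of C are partitioned into a stack of possibly empty sets, called *frames*. Initially C is the only frame.

Every frame except the bottom one has an *owner*. This is a big row containing that frame and all frames above it. Current owners are *busy*, and all other rows are *free*.

While the stack is nonempty, let F be the top frame and perform one of the following steps.

1. If |F| ≤ Δ, or no free row meets F, then emit F and pop it. Its owner, if any, becomes free.
2. Otherwise choose a free row r of largest key among those meeting F. Remove D = r∩F from F.
   - (a) If |D| ≤ Δ, emit D.
   - (b) If |D| > Δ, push D as a new frame with owner r. Here r is necessarily big.

A nonempty emitted set is appended to the output as one part. The exception is a set of size greater than Δ, which is appended as singletons in any order.

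**Correctness.** The invariant is that the union of X with the top j frames is convex for every j ≥ 0. Busy rows contain F, so every row splitting F is free. Lemma 7(b) therefore shows that step 2 preserves the invariant. Step 1 clearly preserves it. If step 1 emits more than Δ columns, then no row splits F, and Lemma 7(b) justifies the singletons.

**Basic counts.** When D is pushed with owner r, the row r stays busy until all of D has been emitted. So each incidence (r,y) takes part in at most one push with owner r. The pushed sets therefore have total size at most M, and there are at most M/Δ pushes. Each iteration pushes, pops or emits a column, so there are O(M) iterations.

We maintain all keys explicitly by scanning the rows of each emitted column. Frames are doubly linked lists with size counters, and each column points to its frame. All this costs O(M).

It remains to find r and to list r∩F. We handle small and big rows separately, and take the better of the two candidates.

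### 5.2 Small rows

Small rows are always free. This lets us use one fixed run of Lemma 8, with S the set of small rows.

Call a selected row *awake* if it equals p(x) for some emitted column x. For an unemitted column y lying in a small row, define

> b(y) = the latest row among p(y) and the awake rows containing y.

When a row wakes up, scan it once and update b. Maintaining b thus costs O(M) in total, and there are at most M changes.

**Claim 11.**

(a) The row b(y) has the largest key among the small rows containing y.

(b) If r is awake and has the largest key among the small rows meeting F, then r∩F = {y ∈ F : b(y) = r}.

*Proof.* (a) Let r be a small row of largest key containing y. Choose z ∈ {y}∪(r∩X∩C) with q = p(z) latest. By (∗), q contains y and r∩X. Hence a(q) ≥ a(r). Moreover q ≥ p(y), and q is one of the candidates in the definition of b(y).

Suppose b(y) is later than q. Then b(y) = p(x) for an emitted column x. By Lemma 7(a),

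$$x\in b(y)\cap X\subseteq r\cap X\subseteq q.$$

This contradicts the fact that p(x) is the first selected row containing x. So b(y) = q.

(b) Suppose y ∈ r∩F and b(y) ≠ r. Then b(y) > r ≥ p(y). So b(y) = p(x) for an emitted column x, and x ∉ r because r precedes p(x). But a(b(y)) ≤ a(r), so Lemma 7(a) gives b(y)∩X ⊆ r, a contradiction. The reverse inclusion is immediate. ∎

By (a), it suffices to maximize a(b(y)) over y ∈ F. Suppose step 2 chooses the resulting row r = b(y).

- If r is awake, (b) describes r∩F.
- If r is not awake, then r = p(y). We find r∩F by scanning r. The ensuing emission contains y and wakes r, so this scan happens at most once per row.

**Bundles.** We store the set {y ∈ F : b(y) = r} in a doubly linked list called the *bundle* (r,F). Each frame has a priority queue of its bundles, keyed by a(r). It also has a list of *pending* columns and a list of *stale* bundles.

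Bundles are created, deleted and re-keyed only in the top frame. Each row can therefore keep its bundles on a stack, in frame order. Its bundle in the top frame, if any, is found in constant time. The update rules are as follows.

- Initially every column with b(y) defined is pending. When b(y) changes or y moves to a new frame, unlink y from its bundle or pending list and make it pending in its current frame. Emitted columns are simply unlinked.
- When a(r) changes or a bundle of r is deleted, mark the highest remaining bundle of r as stale.
- Before each iteration, clean the top frame. First re-key its stale bundles. Then move its pending columns into their bundles, creating bundles as needed. Finally, delete the bundle at the head of the queue for as long as that bundle is empty.
- When a frame is popped, delete its bundles.

The highest bundle of each row always has the correct key or is marked stale. Every bundle of the top frame is the highest bundle of its row. So after cleaning, the head of the queue gives the required small row and its bundle. The queue is empty exactly when no small row meets F.

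There are O(M) changes of b, column moves and key increments. Each bundle creation is charged to a pending column, and each deletion to a creation. Hence there are O(M) list and queue operations.

**Constant-time queues.** Keys of small rows are at most Λ²+Λ, which is polylogarithmic in N. Let β = max{2, ⌈(log N)/2⌉}. Take a complete β-ary tree of constant depth with a leaf for every possible key.

A queue has one record for each tree node whose subtree contains a key present in the queue. At a leaf, the record is a doubly linked list of bundles. At an internal node, it is a β-bit mask of the nonempty children. A table of size 2^β = O(√N) gives the highest set bit of a mask. Insertion, deletion and finding a maximum then take constant time.

All frames share one tree. Each node keeps its records on a stack, tagged by frame. Only the top frame's queue is accessed, so a required record is either on top of its stack or absent. The tree and the table form the one-time preprocessing. All record stacks are empty again when the procedure ends.

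Small rows therefore cost O(M) in total.

### 5.3 Big rows

If there are no big rows, we are done. Otherwise partition C into *types*: two columns have the same type if they lie in the same big rows. This takes O(M) time by string sorting.

Let t be the number of types. Apply Lemma 5 to the transposed submatrix of big rows. It shows that at most 1 + (M/Δ)L¹⁰ types lie in at most L¹⁰ big rows. At most M/L¹⁰ types lie in more. Thus

$$t\le 3M/L^{10}. \tag{1}$$

A type is *live* if it has an unemitted column. Only big rows cause pushes, so all unemitted columns of a type lie in one frame. We keep a list of the unemitted columns of each type, and a list of the live types of each frame.

An emission *affects* a type τ if it contains a column of τ and, at that moment, some free big row contains τ. Only affected types contribute to changes in the keys of free big rows. Let e_τ be the number of ones of the view in the columns of τ, and put

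$$w_\tau=\min\{\,|\tau|,\ 1+\lfloor\sqrt{2e_\tau}\rfloor\,\}.$$

**Claim 12.** At most w_τ emissions affect τ.

*Proof.* The bound |τ| is clear. An emission that meets τ in step 1, or in step 2(a) with a big row, takes all remaining columns of τ. There is at most one such emission.

The other affecting emissions come from small rows r₁,…,r_j, in this order. These rows are distinct, because after its emission rᵢ has no unemitted column in τ.

When rᵢ is chosen, some free big row s contains τ. The rows s and rᵢ share a column of F, and a(s) ≤ a(rᵢ) by the choice in step 2. By Lemma 7(a), rᵢ contains every previously emitted column of τ. It also contains a new one, so |rᵢ∩τ| ≥ i. Hence j(j+1)/2 ≤ e_τ. ∎

By (1) and the Cauchy–Schwarz inequality,

$$\sum_\tau w_\tau\le t+\sqrt{2Mt}=O(M/L^5).$$

Before starting the procedure, form the submatrix consisting of the big rows and w_τ columns from each type τ. Since w_τ ≥ 1, its rows are distinct and nonempty. Order them by Lemma 9 with k = L², in O(M) time.

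Let ρ_τ be one plus the number of runs of a column of type τ. Lemma 9 gives

$$\sum_\tau w_\tau\rho_\tau=O\Big(\frac{M}{L^2}+\frac{M}{L^5}\,L^2\,L\Big)=O(M/L^2). \tag{2}$$

**Segment trees.** We use a structure that holds a value for each big row and a set of *stored* types. It supports the following operations.

| Operation | Time |
|---|---|
| Store or remove a type τ | O(ρ_τ L) |
| Add a number to the values of all big rows containing τ | O(ρ_τ L) |
| Set the value of one row | O(L) |
| Find a row of largest value among those containing a stored type | O(1) |
| List the stored types contained in a given row | O(L + output) |

This is Bentley's segment tree with range additions. Its leaves are the big rows in the order just computed. Each run decomposes into O(L) canonical nodes. A stored type is put on a list at each canonical node of each of its runs, with back pointers for removal.

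Each node v has an offset, and the value of a row is the sum of the offsets on its root-to-leaf path. Maintain the following quantities, together with leaves attaining them.

- all(v) is the offset of v plus the larger all-value of its children. At a leaf it is the offset.
- cov(v) equals all(v) if the list at v is nonempty. Otherwise it is the offset of v plus the larger cov-value of its children, or −∞ at a leaf.

Updating one run changes O(L) nodes. The maximum query reads cov at the root. The listing query reads the lists on one root-to-leaf path, where each type appears at most once.

**Following the stack.** We use the smaller-half technique, as in [13]. Keep L+1 segment trees T₀,…,T_L. In every tree, a free big row has its key as its value, and a busy row has value −∞.

Each frame has an *index*, and the bottom frame has index 0. Indices do not decrease going up the stack. The tree T_h stores exactly the live types of the highest frame of index h, and stores none if there is no such frame.

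The tree of the top frame thus gives the best free big row r meeting F, or reports −∞ if there is none. It also lists r∩F in O(L + |r∩F|) time. We maintain these invariants as follows.

- **Push.** Let F have index h and f live types before the push, and let d of these types go to D. If d ≤ f/2, give D index h+1 and move its types from T_h to T_{h+1}. Otherwise give D index h and remove the types of F∖D from T_h. Set the owner's value to −∞ in all trees.
- **Emission of D.** For every affected type τ, add |D∩τ| to the rows containing τ, in all trees. Remove the types that cease to be live. The affected types are found while scanning the rows of the emitted columns.
- **Pop.** If the new top frame has the same index as the popped frame, store its live types again. Set the released owner's value to its current key in all trees.

A frame of index h has at most t/2^h live types and is nonempty when created. So h ≤ L.

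**Cost.** Whenever a push moves or removes a type, the number of live types in that type's frame at least halves. This number never increases. So each type is stored and removed O(L) times, at total cost O(L² Σ ρ_τ).

By Claim 12, the additions cost O(L² Σ w_τ ρ_τ). Both costs are O(M) by (2).

Initializing the values and updating owners cost O(L²M/Δ). Step 2 chooses a big row at most M/Δ + t times, since each such choice causes a push or exhausts a type. So the listing queries cost O(M) in total.

This proves Proposition 10. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** First suppose that the matrix is totally balanced. We compute a layering into singletons in three rounds. Each round begins by building the views of the current layering in O(N) time.

*Round 1.* Apply Proposition 10 to the layer (∅,V), for which κ = 0. This gives a layering whose parts have at most Λ columns.

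*Round 2.* Every view now has κ ≤ Λ² and M ≤ Λ+Λ³. Apply Proposition 10 to each view. The total time is O(N). The resulting parts have at most

$$\lambda=\lceil\log(\Lambda^3+\Lambda+1)\rceil^{20}=O\big((\log\log N)^{20}\big)$$

columns.

*Round 3.* A layer can be refined into singletons by the following direct procedure. Take a part F with at least two columns, and compute keys relative to the union of all earlier parts. If some row of the view splits F, choose such a row r of largest key and replace F by r∩F followed by F∖r. Otherwise replace F by singletons. Repeat.

This procedure is correct by Lemma 7(b). It reads only the view and takes time polynomial in λ.

Number the rows and columns of each view locally. A view has at most λ columns, at most λ² rows, and κ ≤ λ². It can therefore be encoded in O(λ³) = o(log N) bits. For N above an absolute constant, the code has at most (log N)/2 bits and can be assembled in time linear in the size of the view.

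Keep a table indexed by these codes. Run the direct procedure once for each code that occurs, and copy its answer for later occurrences. This is the usual treatment of very small subproblems; compare [9]. The total time is O(N + √N·λ^{O(1)}) = O(N). For N below the constant, use the direct procedure on the whole matrix.

We now have a layering into singletons, and hence a nested ordering. Lemma 6 turns it into a Γ-free ordering.

Now consider an arbitrary input. There is an absolute constant K such that, on totally balanced inputs, the three rounds use at most KN steps and KN words of memory. Run them on a copy of the input with these limits enforced. Reject if a limit is exceeded, an illegal operation occurs, or the output is not a permutation of V. Otherwise apply the test of Lemma 6.

Every totally balanced matrix is accepted. By Lemma 6, no other matrix is accepted. ∎

**Proof of Corollary 2.**

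1. A graph is chordal bipartite exactly when it is bipartite and its biadjacency matrix is totally balanced.

2. A hypergraph is β-acyclic exactly when its incidence matrix is totally balanced; this restates the absence of β-cycles [5]. A nest point is a vertex whose incident hyperedges form a chain. The reverse of our nested ordering removes a nest point at every step.

3. Farber [6] proved that G is strongly chordal exactly when its closed-neighbourhood matrix is totally balanced. This matrix has size O(n+m). Let v₁,…,vₙ be the nested ordering computed above. In G[v₁,…,vᵢ], the closed neighbourhoods of vᵢ and of its neighbours form a chain. So vₙ,…,v₁ is a simple elimination ordering. Sawada and Spinrad [14] convert any simple elimination ordering of a strongly chordal graph into a strong elimination ordering in O(n+m) time. ∎

Algorithms that run in linear time once a strong elimination ordering is supplied now run in linear time from the graph alone. Examples are Farber's algorithms for minimum-weight domination and independent domination in strongly chordal graphs [7].
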